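\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\cV}{\mathcal V}\newcommand{\cN}{\mathcal N}\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}\newcommand{\cG}{\mathcal G}\newcommand{\bn}{\mathbf n}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}\newcommand{\fj}{\mathfrak j}\newcommand{\fb}{\mathfrak b}
\newcommand{\jp}[1]{\langle #1\rangle}\newcommand{\od}{\omega\cdot\partial}
\newcommand{\ad}{\operatorname{ad}}\newcommand{\diag}{\operatorname{diag}}\newcommand{\Leb}{\operatorname{Leb}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}\newtheorem{hp}{Hypothesis}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}\newtheorem{cd}[thm]{Condition}
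\numberwithin{equation}{section}

\begin{document}
\title[Stable tori for nonlinear wave equations]{Linearly stable quasiperiodic solutions of nonlinear wave equations on tori of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct linearly stable invariant tori for the autonomous nonlinear wave equation with a finite-rank Fourier multiplier, on any flat torus and for any smooth nonlinearity $f(x,u)$. The variational equation along each torus is reduced to constant coefficients in every Sobolev space. This is the wave counterpart of the Eliasson--Kuksin theorem for the nonlinear Schr\"odinger equation. The proof removes double resonances between Floquet exponents, as is done for energies in the theory of Anderson localization.
\end{abstract}
\maketitle

\section{Introduction and main results}
This paper concerns the nonlinear wave equation
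\begin{equation}\label{nlw}
\partial_t^2u+D_\xi^2u+\varepsilon f(x,u)=0,\qquad x\in M,
\end{equation}
where $M$ is a flat torus of dimension $d\ge1$, $u$ is real, and $\xi\in\Omega:=[1,2]^b$ is a parameter. Let $e^{ij\cdot x}$, with $j$ in a lattice $\Gamma\subset\R^d$, be the characters of $M$. Fix a mass $m>0$ and distinct members $\chi_1,\dots,\chi_b$ of the real orthonormal basis $\{1,\sqrt2\cos j\cdot x,\sqrt2\sin j\cdot x\}$. The Fourier multiplier $D_\xi$ is given by
$$D_\xi\chi_l=\xi_l\chi_l\quad(1\le l\le b),\qquad D_\xi=\sqrt{-\Delta+m}\ \text{ on }\{\chi_1,\dots,\chi_b\}^\perp .$$

For $d=1$, the KAM theory begun by Kuksin \cite{Kuk87} and Wayne \cite{Way90} produces quasiperiodic solutions of such equations together with their linear stability. For $d\ge2$, Bourgain \cite{Bou98,Bou05} constructed quasiperiodic solutions of Schr\"odinger and wave equations by a multi-scale method, which does not address stability. Eliasson and Kuksin \cite{EK10} then obtained linearly stable tori for the Schr\"odinger equation. Their proof uses the gaps between the frequencies $|j|^2$. For the wave equation the differences of the frequencies are dense in $\R$, and the usual second Melnikov conditions are false. Berti and Bolle \cite{BB12} recorded the corresponding KAM theorem as an open problem (see also the introduction of \cite{BFPT24}): \textbf{does the nonlinear wave equation on a torus of dimension $d\ge2$ have reducible, linearly stable KAM tori?}

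We show that it does, for equation \eqref{nlw} with \textbf{any $d$, any number $b$ of frequencies, any flat metric and any smooth $f$}, when $\varepsilon$ is small and $\xi$ lies outside a set of small measure.

\subsection{Main results}
\underline{Assumption on $f$:} $f\in C^\infty(M\times\R;\R)$. No symmetry or nondegeneracy is required.

\underline{The unperturbed torus:} We fix $a_1,\dots,a_b>0$ and put
$$u_0(\varphi,x)=\sum_{l=1}^ba_l\cos\varphi_l\,\chi_l(x),\qquad\varphi\in\T^b=(\R/2\pi\Z)^b.$$
Then $u_0(\xi t,x)$ solves \eqref{nlw} for $\varepsilon=0$.

Let $e_j=e^{ij\cdot x}$, except that a pair $e_{\pm j}$, $j\ne0$, whose span contains some $\chi_l$ is replaced by $\sqrt2\cos j\cdot x$, $\sqrt2\sin j\cdot x$. Thus $\chi_l=e_{j_l}$. Put $\cA=\{j_1,\dots,j_b\}$, $\Gamma_\perp=\Gamma\setminus\cA$, $\jp j=1+|j|$ and
$$\mathcal H^s=H^{s+\frac12}(M;\R)\times H^{s-\frac12}(M;\R),\qquad \mathfrak h^s=\Big\{z\in\C^{\Gamma_\perp}:\sum\jp j^{2s}|z_j|^2<\infty\Big\}.$$

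\begin{thm}\label{main}
For every $\gamma_0>0$ there is $\varepsilon_0>0$ with the following property. For $0<|\varepsilon|\le\varepsilon_0$ there is a Borel set $\Xi\subset\Omega$ with $\Leb(\Omega\setminus\Xi)\le\gamma_0$ such that, for every $\xi\in\Xi$:
\begin{itemize}
\item[\textbf{(1)}] There are a Diophantine vector $\omega$ and a real $u\in C^\infty(\T^b\times M)$, with $|\omega-\xi|+\|u-u_0\|_{C^2}\le|\varepsilon|^{1/9}$, such that $u(\varphi+\omega t,x)$ solves \eqref{nlw} for every $\varphi$.
\item[\textbf{(2)}] There are real-linear symplectic maps $\Psi(\varphi)$ such that $(w,\partial_tw)=\Psi(\varphi+\omega t)(\mathsf y,z)$ transforms the variational equation
\begin{equation}\label{var}
\partial_t^2w+D_\xi^2w+\varepsilon\,\partial_uf\big(x,u(\varphi+\omega t,x)\big)w=0
\end{equation}
into the constant system
$$\dot{\mathsf y}=\mathsf J\mathsf y\quad(\mathsf y\in\R^{2b}),\qquad i\dot z_j=\mu^\infty_jz_j\quad(j\in\Gamma_\perp).$$
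For every $s\ge0$, the maps $\Psi(\varphi):\R^{2b}\times\mathfrak h^s\to\mathcal H^s$ and their inverses are uniformly bounded and strongly continuous in $\varphi$. The $\mu_j^\infty$ are real, and $|\mu_j^\infty-\sqrt{|j|^2+m}\,|\le|\varepsilon|^{1/9}\jp j^{-1}$.
\item[\textbf{(3)}] The tangent vectors $\mathbf t_l=(\partial_{\varphi_l}u,\ \omega\cdot\partial_\varphi\partial_{\varphi_l}u)$ of the torus have the form $\mathbf t_l(\varphi)=\Psi(\varphi)(\mathsf y_l,0)$, and $\operatorname{Ran}\mathsf J\subset\operatorname{span}\{\mathsf y_l\}\subset\ker\mathsf J$. In particular $\mathsf J^2=0$.
\end{itemize}
\end{thm}

So the only growth in \eqref{var} is the linear shear along the torus, which is also present in integrable systems.

\begin{cor}\label{cor}
Let $\xi\in\Xi$ and $s\ge0$. For every solution of \eqref{var} in $\mathcal H^s$ there is $c\in\R^b$ such that
$$(w,\partial_tw)(t)-t\sum_lc_l\mathbf t_l(\varphi+\omega t)$$
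is almost periodic in $\mathcal H^s$, with norm at most $C_s\|(w,\partial_tw)(0)\|_{\mathcal H^s}$. All Lyapunov exponents of the torus vanish.
\end{cor}

\begin{rem}
Part \textbf{(1)} is a statement of a known type; the new content is \textbf{(2)} and \textbf{(3)}. We prove all three, because the stability proof needs control of the dependence of $u$ on $\omega$. As in \cite{Bou05,EK10,GP16}, the equation contains external parameters. We do not claim that $\Psi$ is close in norm to its unperturbed value.
\end{rem}

\subsection{Related work}
\subsubsection{Existence}
The method of Craig--Wayne \cite{CW93} and Bourgain \cite{Bou98} needs only first Melnikov conditions. For wave equations with $d\ge2$ it was carried out by Bourgain \cite{Bou05} with Fourier multipliers, by Berti--Bolle with a multiplicative potential in the forced \cite{BB12} and autonomous \cite{BB20} cases, and by Berti--Maspero \cite{BM19} on general flat tori. These works do not reduce the variational equation.

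\subsubsection{Linear stability}
In higher dimension, reducible tori are known for the Schr\"odinger equation \cite{EK10,PP15}, the beam equation \cite{EGK16}, and the Klein--Gordon equation on spheres \cite{GP16}. In each case the frequencies form well separated groups. For linear waves on tori with a prescribed potential, Eliasson, Gr\'ebert and Kuksin proved almost reducibility (see the account in \cite{Mon19}). Montalto \cite{Mon19} proved reducibility for perturbations that are independent of $x$ up to a finite-rank term. Equation \eqref{var} has two further difficulties. First, $b$ of its unperturbed frequencies coincide with the forcing frequencies. Second, its potential depends on $\omega$ and must be constructed at the same time.

\subsection{Main ideas and new ingredients of the proof}
We eliminate double resonances in the spirit of the proof of Anderson localization by Cao, Shi and Zhang \cite{CSZ26}, and two of its ideas have analogues here. One is to sort resonant roots into equivalence classes under short shifts by the frequency, each class being surrounded by a nonresonant annulus. The other, which has a precursor in \cite{Eli97}, is to detect a double resonance through the resultant of two characteristic polynomials, so that the energy drops out. Our new ingredients are:
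\begin{itemize}
\item[\textbf{(1)}] a transversality estimate for resultants of unbounded degree, valid without self-adjointness;
\item[\textbf{(2)}] a reduction scheme that includes the resonant tangential modes and runs at one fixed frequency;
\item[\textbf{(3)}] a way to obtain a tame inverse from a reduction that is not tame.
\end{itemize}

\subsubsection{Resultants and classes of Floquet exponents}
Floquet exponents take the place of energies. In \cite{CSZ26} the number of roots is bounded, whereas here it is a power of the size of the box. The analogue of the resultant is $\det(K\otimes1-1\otimes K+\omega\cdot n)$, and we estimate the matrix rather than its determinant (Lemma \ref{meas}). This separates the exponents for long shifts $n$. A chain of short resonances then cannot add up to a long shift, which gives the annulus and the classes (Proposition \ref{classes}). Each class is moved to a common value by a rotation in $\varphi$, as in \cite{Eli92}.

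\subsubsection{Reduction at a fixed frequency}
All conditions on $\omega$ refer to finite sections of the original operator, so the conjugations may depend on $\omega$ discontinuously. We first make the perturbation smoothing, using the separation of singular sites of \cite{Bou05,BB12,BM19}. A KAM scheme with loss of derivatives, as in \cite{BBHM18,Mon19}, then applies. The tangential block is controlled by the isotropy of the torus, a classical device (cf.\ \cite{BB15}).

\subsubsection{From reduction to existence}
The reduction loses a number of derivatives proportional to $s$, which is too much for a Newton scheme. We use it only at one fixed regularity, to produce localized approximate columns of the Green's function. Their locality gives tame bounds for all $s$ (Lemma \ref{inv}).

\subsection{Organization of the paper}
Section \ref{S2} contains the conditions on $\omega$ and the measure estimate. Section \ref{S3} analyzes the resonances, and \S\ref{S4} carries out the inductive reduction. Theorem \ref{main} \textbf{(1)} is proved in \S\ref{S5}, and the remaining statements in \S\ref{S6}. Two arithmetic lemmas are proved in the appendices.

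\subsection{Some notation}
\begin{itemize}
\item We write $\od=\omega\cdot\partial_\varphi$ and $r(j,k)=\max(\jp j,\jp k)$. For $y=(n,j)\in\Z^b\times\Gamma$, put $\jp y=1+|n|+|j|$. The Sobolev norm on $\T^b\times M$ with weight $\jp y^s$ is $\|\cdot\|_s$. The projection onto the modes with $\jp y\le t$ is $P_t$, and $P_t^\perp=1-P_t$. The projection of $L^2(M)$ onto $\chi_l$ is $\Pi_l$. Tori carry probability measures, and unmarked norms are $L^2$ or operator norms.
\item We fix the exponents
$$p=b+d+1,\qquad\tau_0=2(b+d)(d+1)+4,\qquad\tau_1=6(b+d)+b+2,$$
$$\tau_2=\tau_0+\tau_1+d,\qquad\tau=3\tau_2+d.$$
Constants $c,C$ may depend on $M,m,f,\chi_l,a_l$ and on the number $\gamma$ of \S\ref{S2}.
\item A \emph{family} is a function $B(\varphi)$ whose values are operators on $L^2(M)^2$. It also acts on functions of $(\varphi,x)$. Its Fourier coefficients $\hat B(n)_{jk}$ in the basis $(e_j)$ are $2\times2$ matrices, normed by the sum of the moduli of their entries. A family $R$ is \emph{smoothing} if
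$$|R|_s:=\sum_{n,j,k}(1+|n|+|j|+|k|)^s|\hat R(n)_{jk}|<\infty\quad\text{for all }s.$$
One has $|R_1\cdots R_q|_s\le q^s\sum_i|R_i|_s\prod_{k\ne i}|R_k|_0$.
\item Let $\sigma(z_+,z_-)=(z_+,-z_-)$ and $\iota(z_+,z_-)=(\bar z_-,\bar z_+)$. A family $B$ is \emph{Hamiltonian} if it is fixed by the two involutions $B\mapsto\sigma B^*\sigma$ and $B\mapsto-\iota B\iota$. An invertible family $\Phi$ is \emph{symplectic} if $\Phi^*\sigma\Phi=\sigma$ and $\iota\Phi=\Phi\iota$. If $X$ is bounded and Hamiltonian, then $e^{iX}$ is symplectic, and $\ad_XB:=i[B,X]$ is Hamiltonian whenever $B$ is.
\item Put $K_B=-i\od+B$. We say that $\Phi$ \emph{conjugates} $B$ to $B'$ if $K_B\Phi=\Phi K_{B'}$. For Hamiltonian $H$, the map $X\mapsto i[K_H,X]$ commutes with both involutions. If $i[K_H,X]=-B$, then $e^{iX}$ conjugates $H+R$ to
\begin{equation}\label{lie}
H+R-B+\sum_{q\ge1}\ad_X^q\Big(\frac R{q!}-\frac B{(q+1)!}\Big).
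\end{equation}
\end{itemize}

\section{Elimination of double resonances}\label{S2}
We use $\omega\in\Omega$ as the parameter and recover $\xi$ at the end. Write $D=D_\omega$ and $De_j=\lambda_je_j$.

\subsection{The linearized operator}
A \emph{potential} is an operator $\cV=\sum_l\zeta_l\Pi_l+V(\varphi,x)$ with $\zeta\in\R^b$ and $V$ real and smooth. Put $\|\cV\|_s=|\zeta|+\|V\|_s$ and
$$L=(\od)^2+D^2+\cV,\qquad W=\tfrac12D^{-\frac12}\cV D^{-\frac12}\begin{pmatrix}1&1\\1&1\end{pmatrix},\qquad K=K_{\sigma(D+W)}.$$
The family $\sigma(D+W)$ is Hamiltonian. For $Z=(z_+,z_-)$ and a scalar function $h$, let
$$\fp Z=\frac{D^{-\frac12}(z_++z_-)}{\sqrt2},\qquad\fq Z=\frac{D^{\frac12}(z_+-z_-)}{i\sqrt2},\qquad\fj h=\frac{(D^{-\frac12}h,-D^{-\frac12}h)}{\sqrt2}.$$
Then $\fp\fj=0$, $\fq\fj=-i$, $\fp K=-i(\od\,\fp-\fq)$ and $\fq K=-i(\od\,\fq+(D^2+\cV)\fp)$. Hence
\begin{equation}\label{LK}
L\fp=i(\fq+\od\,\fp)K,\qquad\text{and}\qquad KZ=\fj Lw\ \text{ if }(\fp Z,\fq Z)=(w,\od w).
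\end{equation}

\subsection{Two conditions on the frequency}
Fix a small $\gamma>0$. Let $Q(t,x)=|x|^2-t^2$ on $\R^{1+d}$, and let $Q(\cdot,\cdot)$ be the associated bilinear form.

\begin{cd}[Arithmetic]\label{cA}
\textbf{(1)} Let $N\ge1$ be an integer, $q\le d+1$, and $(n_i,k_i)\in\Z^b\times\Gamma$ with $|n_i|+|k_i|\le N$ for $1\le i\le q$. Put $v_i=(\omega\cdot n_i,k_i)$. Then $|\det(Q(v_i,v_l))|\ge\gamma N^{-\tau_0}$, unless this determinant vanishes identically in $\omega$.

\textbf{(2)} $|\omega\cdot n+\lambda_j+\lambda_k|\ge\gamma(\jp n\jp j\jp k)^{-p}$ for all $n\in\Z^b$ and $j,k\in\Gamma_\perp$.
\end{cd}

By Lemma \ref{arith}, this excludes a set of measure $O(\sqrt\gamma)$. Taking $q=1$ and $k_1=0$ gives
\begin{equation}\label{dc}
|\omega\cdot n|\ge c_0|n|^{-\tau_0}\qquad(n\ne0).
\end{equation}
Part \textbf{(2)}, applied to $(2n,j,j)$, also bounds $|\omega\cdot n+\lambda_j|$ from below.

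For $40\le|n|\le N$, let $K_{n,N}$ be the direct sum of the $1\times1$ zero matrix and the compression of $K$ to the box
$$\Lambda(n,N)=\{(n',j):|n'|\le|n|/100,\ \jp j\le N\}.$$
We set $\sigma=1$ on the extra coordinate, which stands for the Floquet exponent $0$ of the tangential modes. The matrix $\sigma K_{n,N}$ is self-adjoint.

\begin{defn}
For real $\theta$, a \emph{$(\theta,\rho)$-quasimode} of $K_{n,N}$ is a unit vector $\psi$ with
$$\|(K_{n,N}-\theta)\psi\|\le\rho,\qquad|\jp{\sigma\psi,\psi}|\ge\tfrac12 .$$
The pair $(\omega,\cV)$ is \emph{$\rho$-doubly resonant at scale $N$} if, for some $40\le|n|\le N$ and some $\theta$, the matrix $K_{n,N}$ has both a $(\theta,\rho)$-quasimode and a $(\theta+\omega\cdot n,\rho)$-quasimode.
\end{defn}

\begin{cd}[No double resonance up to scale $N'$]\label{cB}
For every integer $N\le N'$, the pair $(\omega,\cV)$ is not $\gamma N^{-\tau_1}$-doubly resonant at scale $N$.
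\end{cd}

\subsection{Transversality of the resultant}
\begin{lem}\label{meas}
Suppose that $\cV$ depends on $\omega\in\Omega$ and is sufficiently small in $C^2(\Omega;\|\cdot\|_p)$. Then the set of $\omega$ for which $(\omega,\cV(\omega))$ is $\rho$-doubly resonant at scale $N$ is closed and has measure at most $CN^{\tau_1-2}\rho$. Here $C$ does not depend on $\gamma$.
\end{lem}

\begin{proof}
Closedness follows from compactness. Fix $n$ and put
$$\mathcal R=K_{n,N}\otimes1-1\otimes K_{n,N}+\omega\cdot n,\qquad\Sigma=\sigma\otimes\sigma.$$
The determinant of $\mathcal R$ is the resultant of the characteristic polynomials of $K_{n,N}+\omega\cdot n$ and $K_{n,N}$. The matrix $\mathcal S=\Sigma\mathcal R$ is self-adjoint, of size $q\le CN^{2(b+d)}$. At a double resonance, the tensor product $v$ of the two quasimodes is a unit vector with
\begin{equation}\label{qm}
\|\mathcal Sv\|\le2\rho,\qquad|\jp{\Sigma v,v}|\ge\tfrac14 .
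\end{equation}
The exponent $\theta$ has disappeared.

Restrict $\omega$ to a line $\omega_0+tn/|n|$. There $\|\partial_tK_{n,N}\|\le|n|/100+2$ and $\|\partial_t^2K_{n,N}\|\le\frac12$. Hence
$$\big\|\mathcal S'(t)-|n|\Sigma\big\|\le|n|/50+4\le|n|/8,\qquad\|\mathcal S''(t)\|\le1.$$
Let $I$ be an interval of length at most $1/(32q)$, and fix $t_*\in I$. Suppose that $I$ contains points $t_0,\dots,t_q$, at mutual distance at least $128q\rho$, which carry unit vectors $v_i$ satisfying \eqref{qm}. By self-adjointness, $|\jp{(\mathcal S(t_i)-\mathcal S(t_k))v_i,v_k}|\le4\rho$. Dividing by $t_i-t_k$ gives
$$|\jp{\mathcal S'(t_*)v_i,v_k}|\le\frac{4\rho}{128q\rho}+\frac1{32q}=\frac1{16q}\qquad(i\ne k).$$
On the other hand $|\jp{\mathcal S'(t_*)v_i,v_i}|\ge|n|/8$. These numbers form a strictly diagonally dominant matrix of size $q+1$ and rank at most $q$, which is impossible.

So the resonant part of $I$ has measure at most $256q^2\rho$, and that of the whole line at most $Cq^3\rho$. Now apply Fubini's theorem and sum over $|n|\le N$.
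\end{proof}

\section{Resonance analysis}\label{S3}
Let $C_0=C_0(b,d)$ be the exponent in Lemma \ref{chain}, and put
$$\vartheta=\frac1{4(C_0+1)(\tau_0+1)},\qquad\bar s=\lceil(11\tau+5p)/\vartheta\rceil+p+1.$$
Throughout \S\S\ref{S3}--\ref{S4}, $\eta>0$ is sufficiently small and $\cN\in[\eta^{-1},\infty]$. We fix $\omega$ and $\cV$, and assume:
\begin{itemize}
\item[\textbf{(S1)}] Condition \ref{cA} holds, and Condition \ref{cB} holds up to scale $\cN^2$.
\item[\textbf{(S2)}] $\|\cV\|_{\bar s}\le\eta$.
\item[\textbf{(S3)}] There is a real smooth $u$ with $\|u-u_0\|_{\bar s}\le\eta$ and $\|L\partial_{\varphi_l}u\|_0\le\cN^{-4\tau}$ for all $l$.
\end{itemize}
Constants do not depend on $\eta,\cN,\omega,\cV,u$.

\subsection{Removal of the nonresonant entries}
The entry of $\hat B(n)_{jk}$ with row sign $\varsigma$ and column sign $\varsigma'$ has the \emph{divisor} $\Delta=\omega\cdot n+\varsigma\lambda_j-\varsigma'\lambda_k$. Call the entry \emph{nonresonant} if $j,k\notin\cA\cup(-\cA)$ and
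$$|\Delta|\ge\jp{j-k}/r(j,k),$$
and \emph{resonant} otherwise. The projection $\pi$ onto the nonresonant entries preserves Hamiltonian families.

For $g\ge0$ on $\Z^b\times\Gamma$, let $[g]_s=\sum\jp y^sg(y)$. We write
$$B\prec_0g\ \text{ if }\ |\hat B(n)_{jk}|\le\frac{g(n,j-k)}{\jp{j-k}},\qquad B\prec_1g\ \text{ if }\ |\hat B(n)_{jk}|\le\frac{g(n,j-k)}{r(j,k)}.$$

\begin{lem}\label{nf}
There are Hamiltonian families $X\prec_0g$ and $Y\prec_1g$, with $[g]_s\le C_s\|\cV\|_{s+p+1}$ for all $s\ge0$, such that $e^{iX}$ conjugates $\sigma(D+W)$ to $\sigma D+(1-\pi)Y$.
\end{lem}

\begin{proof}
We have $(\lambda_j\lambda_k)^{-1/2}\le C\jp{j-k}/r(j,k)$, and only finitely many $e_j$ differ from exponentials. So $\sigma W\prec_1g_0$ with $[g_0]_s\le C_s\|\cV\|_{s+p+1}$.

Given $Y$, define $X$ by multiplying the entries of $\pi Y$ by $i/\Delta$. Then $i[K_{\sigma D},X]=-\pi Y$, and $Y\prec_1g$ implies $X\prec_0g$. By \eqref{lie}, it suffices to solve
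$$Y=\sigma W+\sum_{q\ge1}\ad_X^q\Big(\frac{\sigma W}{q!}-\frac{\pi Y}{(q+1)!}\Big).$$
This equation determines recursively a series $Y=\sum_{q\ge1}Y_q$, with $Y_q$ Hamiltonian and homogeneous of degree $q$ in $W$.

Since $r(j,k)\le\jp{j-l}\,r(l,k)$, the relations $B\prec_1g_1$ and $X\prec_0g_2$ imply $\ad_XB\prec_12g_1*g_2$. Hence $Y_q\prec_1c_qg_0^{*q}$, where $c(t)=\sum_{q\ge1}c_qt^q$ solves $c=t+(e^{2c}-1)(t+c)$. The implicit function theorem gives $c_q\le C^q$. Finally $[g_0^{*q}]_s\le q^{s+1}[g_0]_s[g_0]_0^{q-1}$ and $[g_0]_0\le C\eta$. So $g=\sum c_qg_0^{*q}$ satisfies the stated bound for every $s$.
\end{proof}

In the same way, the entries of $e^{\pm iX}-1$ are bounded by $g'(n,j-k)$, where $[g']_s\le C_s[g]_s$.

Let $\varrho_*$ be a large constant. Call $(n,j,k)$ \emph{short} if
$$r(j,k)\ge\varrho_*,\qquad|n|+|j-k|\le r(j,k)^\vartheta .$$
Split $(1-\pi)Y=Y^\flat+R^\flat$, where $Y^\flat$ consists of the short entries. The other entries satisfy $r(j,k)\le C\jp{(n,j-k)}^{1/\vartheta}$. So $R^\flat$ is smoothing, with
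\begin{equation}\label{Rflat}
|R^\flat|_s\le C_s[g]_{(s+p)/\vartheta}.
\end{equation}
A short entry has $j,k\notin\cA\cup(-\cA)$. If its signs are opposite, then $|\Delta|>2$ and it is nonresonant. Hence $Y^\flat=\diag(\mathsf p,-\bar{\mathsf p})$ with $\mathsf p(\varphi)$ self-adjoint on $L^2(M)$.

\subsection{Clusters along the light cone}
A \emph{gauge} with constant $C_U$ is a function $U(\varphi)$, with unitary values on $L^2(M)$, such that $\hat U(n)_{jk}=0$ unless
$$|n|\le C_U\jp k^{1/2},\qquad C_U^{-1}\le\jp j/\jp k\le C_U .$$
Products and inverses of gauges are gauges, and $U^\sharp=\diag(U,\bar U)$ is symplectic. A gauge sends each dyadic shell into boundedly many neighboring shells. It is therefore uniformly bounded and strongly continuous on every $H^s(M)$. Counting entries gives
\begin{equation}\label{gR}
|(U^\sharp)^{-1}RU^\sharp|_s\le C_s|R|_{s+2p}.
\end{equation}
For a real sequence $\mu$, let $H(\mu)=\diag(h,-\bar h)$, where $he_j=\mu_je_j$.

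We shall twice use graphs of the following kind. Each vertex $j$ carries a real number $\mu_j$. Each edge $k\to j$ has a label $n\in\Z^b$, and its reverse has the label $-n$. The label of a path is the sum of the labels of its edges. An edge or a path from $k$ to $j$ with label $n$ has \emph{defect} $|\omega\cdot n+\mu_j-\mu_k|$. A path is \emph{simple} if its vertices are distinct.

\begin{lem}\label{graph}
Suppose that all edges in the component of $j_0$, and all simple paths from $j_0$, have label of norm at most $T$ and defect less than $\frac13c_0(3T)^{-\tau_0}$. Let $\bn(j)$ be the label of a simple path from $j_0$ to $j$. Then every edge $k\to j$ of the component has the label $\bn(j)-\bn(k)$.
\end{lem}

\begin{proof}
If the label is $n$, then $n'=\bn(k)+n-\bn(j)$ satisfies $|n'|\le3T$ and $|\omega\cdot n'|<c_0(3T)^{-\tau_0}$. By \eqref{dc}, $n'=0$.
\end{proof}

\begin{prop}\label{first}
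There are a gauge $U_1$, with $U_1\chi_l=e^{-i\varphi_l}\chi_l$, and real numbers $\mu_j$, vanishing on $\cA$, such that $e^{iX}U_1^\sharp$ conjugates $\sigma(D+W)$ to $H(\mu)+R'$. Here $R'$ is smoothing, $|R'|_{11\tau+2p}\le C\eta$, and
$$|\mu_j-\lambda_j-\omega\cdot\bn(j)|\le C\eta/\jp j\quad\text{for some }\bn(j)\in\Z^b\text{ with }|\bn(j)|\le\jp j^{1/2}.$$
\end{prop}

\begin{proof}
Let $j\in\Gamma_\perp$ carry the number $\lambda_j$. Draw an edge $k\to j$ with label $n$ when $(n,j,k)$ is short and the defect is less than $\jp{j-k}/r(j,k)$. Let $j_0$ be an endpoint of an edge, and put
$$\varrho=\jp{j_0}\ge\varrho_*/2,\qquad B=(2\varrho)^\vartheta,\qquad T=2B^{C_0+1}\le\tfrac12\varrho^{1/2}.$$

Consider a simple path $j^0=j_0,j^1,\dots$ with at most $B^{C_0}+1$ edges. By induction along the path, its vertices stay within $T$ of $j_0$, and each edge has $|n|+|j-k|\le B$ and defect at most $4B/\varrho$. Let $n^i$ be the label of the first $i$ edges. Put
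$$\epsilon_i=\omega\cdot n^i+\lambda_{j^i}-\lambda_{j_0},\qquad x_i=(\omega\cdot n^i-\lambda_{j_0},\ j^i)\in\R^{1+d}.$$
Then $|\epsilon_i|\le4T/\varrho\le1$ and $Q(x_i)=-m+2\epsilon_i\lambda_{j^i}-\epsilon_i^2$. Hence $|Q(x_i)-Q(x_{i-1})|\le CB\le B^2$. By Lemma \ref{chain}, the path has fewer than $B^{C_0}$ edges.

It follows that every simple path from $j_0$ has fewer than $B^{C_0}$ edges, label at most $T$, and defect at most $4T/\varrho$. Since $T^{\tau_0+1}\le C\varrho^{1/4}$, Lemma \ref{graph} applies and defines $\bn$ on the component. Put $\bn(j)=0$ at isolated vertices, and let $-\bn(j_l)$ be the $l$-th unit vector.

The gauge $e_j\mapsto e^{i\bn(j)\cdot\varphi}e_j$ conjugates $D+\mathsf p$ to $\diag(\lambda_j+\omega\cdot\bn(j))+\mathsf p'$, where $\mathsf p'$ is self-adjoint and independent of $\varphi$. The operator $\mathsf p'$ is block diagonal over the components. By Schur's test its norm on the component of $j_0$ is at most $C\eta/\varrho$. Diagonalize each block by a constant unitary matrix, and label the eigenvalues using Weyl's inequality. The bound on $R'$ follows from \eqref{Rflat}, \eqref{gR} and the choice of $\bar s$.
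\end{proof}

\subsection{Separation of Floquet exponents}
The next lemma transfers Condition \ref{cB} to any approximate reduction.

\begin{lem}\label{sep}
Given $C_U$, there are $C_1,c_1>0$ such that the following holds for small $\eta$. Let $U$ be a gauge with constant $C_U$, and let $|S|_{3\tau}\le\eta^{1/2}$. Suppose that $\Phi=e^{iX}U^\sharp(1+S)$ is symplectic and conjugates $\sigma(D+W)$ to $H+R$, with $H$ constant. Let
$$r\ge1,\qquad|n|\ge C_1r^{1/2},\qquad N:=\lceil C_1(|n|+r)\rceil\le\cN^2 .$$
Suppose that each of the real numbers $\theta,\theta'$ is either $0$ or an eigenvalue of $H$ with a unit eigenvector $v$, supported in $\jp j\le r$, such that $\sigma v=\pm v$ and $\|Rv\|\le c_1(|n|+r)^{-\tau_1}$. Then
$$|\omega\cdot n+\theta-\theta'|\ge c_1(|n|+r)^{-\tau_1}.$$
\end{lem}

\begin{proof}
Put $\rho=\gamma N^{-\tau_1}$, and take $c_1$ so small that $c_1(|n|+r)^{-\tau_1}\le\rho/40$. We claim that $K_{n,N}$ has a $(\theta,\rho/2)$-quasimode. The same then holds for $\theta'$, and Condition \ref{cB} gives $|\omega\cdot n+\theta-\theta'|>\rho/2$.

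For $\theta=0$ use the extra coordinate. Otherwise let $\psi=\Phi v$. Then
$$\|\psi\|\le1.1,\qquad|\jp{\sigma\psi,\psi}|=1,\qquad\|(K-\theta)\psi\|=\|\Phi Rv\|\le\rho/20.$$
Put $t=|n|/300$. Delete from $S$ the entries with $1+|n'|+|j|+|k|>t$, and from $e^{iX}$ those with $|n'|+|j-k|>t$. This changes $\psi$ by at most $C\eta^{1/2}t^{-3\tau}$, which is less than $\rho/20$ because $N\le C|n|^2$. For large $C_1$, the modified vector is supported in
$$|n'|\le2t+C_U\max(r,t)^{1/2}\le3t,\qquad\jp j\le C_U\max(r,t)+t\le N.$$
So the part of $\psi$ outside $\Lambda(n,N)$ has norm at most $\rho/20$. Restriction to the box commutes with $\sigma$ and $K_{\sigma D}$, and $\|W\|\le1$. The normalized restriction of $\psi$ is therefore the required quasimode.
\end{proof}

\subsection{Equivalence classes}
\begin{prop}\label{classes}
There are a gauge $U$ with $U\chi_l=e^{-i\varphi_l}\chi_l$, real numbers $\tilde\mu_j$ vanishing on $\cA$, and an equivalence relation $\sim$ on $\Gamma_\perp$, with the following properties.
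\begin{itemize}
\item[\textbf{(1)}] $\Phi_0=e^{iX}U^\sharp$ conjugates $\sigma(D+W)$ to $H_0+R_0$, where $H_0=H(\tilde\mu)$, $R_0$ is smoothing, and $|R_0|_{11\tau}\le C\eta$.
\item[\textbf{(2)}] $|\tilde\mu_j-\lambda_j-\omega\cdot\tilde\bn(j)|\le C\eta/\jp j$ for some $\tilde\bn(j)\in\Z^b$ with $|\tilde\bn(j)|\le C\jp j^{1/2}$.
\item[\textbf{(3)}] If $j\sim k$, then $\jp j\le C\jp k$ and $|\tilde\mu_j-\tilde\mu_k|\le2$.
\item[\textbf{(4)}] Let $A\ge1$ and let $\eta$ be small in terms of $A$. If $j,k\in\Gamma_\perp$, $r=r(j,k)\le\cN$ and $|n|\le Ar^{1/2}$, then
$$|\omega\cdot n+\tilde\mu_j-\tilde\mu_k|\ge c_Ar^{-\tau_2},$$
unless $n=0$ and $j\sim k$.
\end{itemize}
\end{prop}

\begin{proof}
Let $j,k\in\Gamma_\perp$ and $r=r(j,k)$. Since $|\mu_j-\jp j|\le C\jp j^{1/2}$,
\begin{equation}\label{comp}
|n|\le Ar^{1/2}\ \text{ and }\ |\omega\cdot n+\mu_j-\mu_k|\le1\quad\Longrightarrow\quad r\le C_A\min(\jp j,\jp k).
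\end{equation}
Apply Lemma \ref{sep} to $U_1$, with $S=0$ and the eigenvectors $(e_j,0)$, $(e_k,0)$. We have $\|R'(e_j,0)\|\le C\eta\jp j^{-\tau_1}$. Together with \eqref{comp}, this shows that for $\eta$ small in terms of $A$,
\begin{equation}\label{annulus}
r\le\cN\ \text{ and }\ C_1r^{1/2}\le|n|\le Ar^{1/2}\quad\Longrightarrow\quad|\omega\cdot n+\mu_j-\mu_k|\ge c_Ar^{-\tau_1}.
\end{equation}
This is the nonresonant annulus.

Let $j$ carry the number $\mu_j$. Draw an edge $k\to j$ with label $n$ when $r\le\cN$, $|n|\le C_1r^{1/2}$ and the defect is less than $\kappa r^{-\tau_2}$. Here $\kappa$ is a small constant. Let $C_2$ be the constant in \eqref{comp} for $A=C_1$. Fix $j_0$ and put $\varrho=\jp{j_0}$. We claim that every simple path from $j_0$ to a vertex $j$ has
$$|\text{label}|\le C_1r(j_0,j)^{1/2},\qquad\text{defect}\le C_3\kappa\varrho^{d-\tau_2}\le1,$$
where $C_3$ does not depend on $\kappa$.

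We use induction on the length. By \eqref{comp} and the claim for shorter paths, all vertices $k$ before the last satisfy $C_2^{-1}\le\jp k/\varrho\le C_2$. Applying \eqref{comp} to the last edge gives $C_2^{-2}\le\jp j/\varrho\le C_2^2$. So the path has at most $C\varrho^d$ edges, each of defect at most $C\kappa\varrho^{-\tau_2}$. This proves the bound on the defect. The label has norm at most $2C_1C_2\varrho^{1/2}$. If its norm exceeded $C_1r(j_0,j)^{1/2}$, then \eqref{annulus} with $A=2C_1C_2$ would give a defect of at least $c\varrho^{-\tau_1}$. For small $\kappa$ this is a contradiction, and the claim follows.

Let the classes be the components of the graph. As $d-\tau_2\le-\tau_0$, Lemma \ref{graph} applies for small $\kappa$. It gives a function $\bn'$ with $|\bn'(j)|\le C\jp j^{1/2}$. Put
$$U_2e_j=e^{i\bn'(j)\cdot\varphi}e_j,\qquad U=U_1U_2,\qquad\tilde\mu_j=\mu_j+\omega\cdot\bn'(j),\qquad\tilde\bn=\bn+\bn',$$
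with $\bn'=0$ on $\cA$. Then $|\tilde\mu_j-\mu_{j_0}|\le1$ on the class of $j_0$, and \textbf{(1)}--\textbf{(3)} follow.

The quantity in \textbf{(4)} equals $|\omega\cdot n''+\mu_j-\mu_k|$, where $n''=n+\bn'(j)-\bn'(k)$. If $|n''|\ge C_1r^{1/2}$, use \eqref{annulus}. Otherwise it is at least $\kappa r^{-\tau_2}$, unless $k\to j$ is an edge with label $n''$. In that case $j\sim k$, and $n=0$ by Lemma \ref{graph}.
\end{proof}

\section{The inductive reduction}\label{S4}
\subsection{Statement of inductive hypotheses}
Each class $\mathcal C$ gives two \emph{normal blocks}
$$\E_{(\mathcal C,+)}=\operatorname{span}\{(e_j,0):j\in\mathcal C\},\qquad\E_{(\mathcal C,-)}=\iota\E_{(\mathcal C,+)}.$$
The \emph{tangential block} $\E_0$ is spanned by the vectors $(\chi_l,0)$ and $(0,\chi_l)$. Let $\jp\alpha$ be the largest $\jp j$ occurring in $\E_\alpha$. All $\jp j$ occurring there are comparable to $\jp\alpha$, and $\dim\E_\alpha\le C\jp\alpha^d$.

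A \emph{normal form} is a constant Hamiltonian operator that preserves every block. It is self-adjoint on each normal block, because $\sigma=\pm1$ there. Put
$$\delta_\nu=\eta^{\frac9{10}(3/2)^\nu},\qquad N_\nu=\delta_\nu^{-1/(4\tau)}.$$

\begin{hp}[Conjugation]\label{h1}
A symplectic family $\Phi_\nu=\Phi_0(1+S_\nu)$ conjugates $\sigma(D+W)$ to $H_\nu+R_\nu$, where $H_\nu$ is a normal form. The families $R_\nu$, $H_\nu-H_0$ and $S_\nu$ are smoothing, and
$$|R_\nu|_{3\tau}\le\delta_\nu,\qquad|R_\nu|_{11\tau}\le1,\qquad|H_\nu-H_0|_{3\tau}\le C\eta,\qquad|S_\nu|_{3\tau}\le\eta^{1/2}.$$
\end{hp}

\begin{hp}[Tangential block]\label{h2}
The matrix $J_\nu=H_\nu|_{\E_0}$ satisfies $\|J_\nu^2\|\le\delta_\nu^{1/3}$.
\end{hp}

Both hypotheses hold for $\nu=0$, with $S_0=0$ and $J_0=0$.

\begin{thm}\label{step}
Hypotheses \ref{h1} and \ref{h2} hold at every step $\nu$ with $N_\nu\le\cN$.
\end{thm}

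\subsection{The inductive step}
Assume the hypotheses at step $\nu$, and let $N_\nu\le\cN$. We first note that
\begin{equation}\label{loc}
\|P_{Ct}^\perp\Phi_\nu^{\pm1}P_t\|+\|P_t\Phi_\nu^{\pm1}P_{Ct}^\perp\|\le Ct^{-3\tau}\qquad(t\ge1).
\end{equation}
Indeed, each of $e^{iX}$, $U^\sharp$ and $1+S_\nu$ has this property, it passes to products, and $\Phi_\nu^{-1}=\sigma\Phi_\nu^*\sigma$.

\subsubsection{Small divisors}
Write $H_{\nu,\alpha}=H_\nu|_{\E_\alpha}$.

\begin{lem}\label{div}
Let $r=\max(\jp\alpha,\jp{\alpha'})\le N_\nu$ and $|n|\le N_\nu$. Suppose that $n\ne0$ or $\alpha\ne\alpha'$. Then the map
$$B\mapsto(\omega\cdot n)B+H_{\nu,\alpha}B-BH_{\nu,\alpha'}$$
has an inverse of norm at most $C(|n|+r)^{3\tau_2}$ on the Hilbert--Schmidt operators $\E_{\alpha'}\to\E_\alpha$. When $\alpha'=0$, the same bound holds for $(\omega\cdot n+H_{\nu,\alpha})^{-1}$.
\end{lem}

\begin{proof}
Let $\Theta_\alpha$ be the spectrum of $H_{\nu,\alpha}$ for a normal block, and let $\Theta_0=\{0\}$. For $\theta\in\Theta_\alpha$ and $\theta'\in\Theta_{\alpha'}$, we show that $x=\omega\cdot n+\theta-\theta'$ satisfies
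\begin{equation}\label{mel}
|x|\ge c(|n|+r)^{-\tau_2}.
\end{equation}
For $\alpha=\alpha'=0$ this is \eqref{dc}. Let $C_1$ now be the constant of Lemma \ref{sep} for the gauge $U$. If $|n|\ge C_1r^{1/2}$, that lemma gives \eqref{mel}, since $\|R_\nu\|\le N_\nu^{-4\tau}$.

It remains to treat $|n|<C_1r^{1/2}$ and $|x|\le1$. By Weyl's inequality, each $\theta\in\Theta_{(\mathcal C,\pm)}$ is within $C\eta\jp\alpha^{-3\tau}$ of $\pm\tilde\mu_j$ for some $j\in\mathcal C$. In particular $|\theta\mp\jp\alpha|\le C\jp\alpha^{1/2}$.
\begin{itemize}
\item If both blocks are normal and have the same sign, then $\jp\alpha$ and $\jp{\alpha'}$ are comparable. Proposition \ref{classes} \textbf{(4)}, with a fixed $A$, gives $|x|\ge cr^{-\tau_2}-C\eta r^{-3\tau}$.
\item Otherwise $r$ and $|n|$ are bounded. By Proposition \ref{classes} \textbf{(2)}, $|x|$ is within $C\eta$ of $|\omega\cdot n'+\lambda_j+\lambda_k|$ or of $|\omega\cdot n'+\lambda_j|$, with bounded $n'$ and bounded $j,k\in\Gamma_\perp$. Condition \ref{cA} \textbf{(2)} gives $|x|\ge c$.
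\end{itemize}
This proves \eqref{mel}.

Diagonalize the self-adjoint blocks. Each operator in the lemma becomes an orthogonal sum of operators $x+\mathcal J$, where $\mathcal J$ is $0$, a multiplication by $\pm J_\nu$, or $[J_\nu,\cdot\,]$. In all cases $\|\mathcal J\|\le1$ and
$$\|\mathcal J^3\|\le8\|J_\nu^2\|\le8N_\nu^{-4\tau_2}\le\tfrac12|x|^3 .$$
The identity $(x+\mathcal J)(x^2-x\mathcal J+\mathcal J^2)=x^3+\mathcal J^3$ completes the proof.
\end{proof}

\subsubsection{The tangential block}
With $u$ as in \textbf{(S3)}, define $Z_l$ by $(\fp Z_l,\fq Z_l)=(\partial_{\varphi_l}u,\od\,\partial_{\varphi_l}u)$. Let $\mathsf y_l$ be the $\E_0$-component of the $\varphi$-average of $\Phi_\nu^{-1}Z_l$, and let $F=\operatorname{span}\{\mathsf y_l\}$.

\begin{lem}\label{tan}
For all $l$ and all $v\in\E_0$,
$$\|\Phi_\nu^{-1}Z_l-\mathsf y_l\|\le C\delta_\nu^{3/4},\qquad\|J_\nu\mathsf y_l\|\le C\delta_\nu,\qquad\operatorname{dist}(J_\nu v,F)\le C\delta_\nu\|v\|.$$
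Moreover $\|J_\nu^2\|\le C\delta_\nu$.
\end{lem}

\begin{proof}
Put $Z_l'=\Phi_\nu^{-1}Z_l$. By \eqref{LK} and \textbf{(S3)}, $\|KZ_l\|\le C\delta_\nu$. Hence $K_{H_\nu}Z_l'=\Phi_\nu^{-1}KZ_l-R_\nu Z_l'$ has norm at most $C\delta_\nu$. Its component with $(n,\alpha)=(0,0)$ is $J_\nu\mathsf y_l$, which gives the second bound.

By Lemma \ref{div}, the other components of $Z_l'$ with $|n|,\jp\alpha\le N_\nu$ have total norm at most $CN_\nu^\tau\delta_\nu$. The remaining ones have total norm at most $CN_\nu^{-3\tau}$, by \eqref{loc} and $\|Z_l\|_{3\tau}\le C$. This gives the first bound.

A computation with $u_0$ in place of $u$ shows that
$$\mathsf y_l=a_l\sqrt{\omega_l/2}\,(-i\chi_l,i\chi_l)+O(\eta^{1/2}).$$
So the $\mathsf y_l$ are uniformly independent, and $\|J_\nu|_F\|\le C\delta_\nu$.

Next, $\jp{\sigma Z_l,Z_k}$ is a multiple of $\int(\od\,\partial_{\varphi_l}u)\,\partial_{\varphi_k}u$. This vanishes, because $\od\,\partial_{\varphi_l}\partial_{\varphi_k}$ is antisymmetric and $u$ is real. Since $\Phi_\nu$ is symplectic,
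$$\jp{\sigma\mathsf y_l,\mathsf y_k}=-\jp{\sigma(Z_l'-\mathsf y_l),Z_k'-\mathsf y_k}=O(\delta_\nu^{3/2}).$$
Thus the $b$-dimensional subspaces $\sigma F$ and $F^\perp$ of $\E_0$ are $O(\delta_\nu)$-close. For $\mathsf y\in F$ we have $\jp{\sigma J_\nu v,\mathsf y}=\jp{\sigma v,J_\nu\mathsf y}$. So $\sigma J_\nu v$ lies within $C\delta_\nu\|v\|$ of $F^\perp$, and hence of $\sigma F$. This is the third bound. Applying $J_\nu$ once more gives the last one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step}]
Write $R_\nu=R^{\rm d}+R^{\rm o}+R^{\rm t}$. Here $R^{\rm t}$ consists of the blocks $\hat R_\nu(n)_{\alpha\alpha'}$ with $\max(|n|,\jp\alpha,\jp{\alpha'})>N_\nu$, and $R^{\rm d}$ of the remaining blocks with $n=0$ and $\alpha=\alpha'$. All three parts are Hamiltonian.

By Lemma \ref{div}, the equation $i[K_{H_\nu},X_\nu]=-R^{\rm o}$ has a unique solution supported on the blocks allotted to $R^{\rm o}$. By uniqueness it is Hamiltonian. Passing from Hilbert--Schmidt norms to sums of entries costs a factor $CN_\nu^d$. So
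\begin{equation}\label{Xnu}
|X_\nu|_s\le C_sN_\nu^\tau|R_\nu|_s=C_s\delta_\nu^{-1/4}|R_\nu|_s .
\end{equation}
Put $\Phi_{\nu+1}=\Phi_\nu e^{iX_\nu}$ and $H_{\nu+1}=H_\nu+R^{\rm d}$. By \eqref{lie},
$$|R_{\nu+1}|_s\le|R^{\rm t}|_s+C_s\delta_\nu^{3/4}|R_\nu|_s .$$
As $|R^{\rm t}|_{3\tau}\le CN_\nu^{-8\tau}=C\delta_\nu^2$, we get $|R_{\nu+1}|_{3\tau}\le\delta_{\nu+1}$. As $|R^{\rm t}|_s\le|R_\nu|_s$, multiplying the estimates of all the steps gives
\begin{equation}\label{high}
|R_{\nu+1}|_s\le C_s|R_0|_s\qquad\text{for every }s.
\end{equation}
In particular $|R_{\nu+1}|_{11\tau}\le1$. Summing over the steps, we also find
$$|H_{\nu+1}-H_0|_{3\tau}\le|R_0|_{3\tau}+\sum_{k\ge1}\delta_k\le C\eta,\qquad|S_{\nu+1}|_{3\tau}\le C\sum_{k\ge0}\delta_k^{3/4}\le\eta^{1/2}.$$
Finally $J_{\nu+1}=J_\nu+O(\delta_\nu)$. By Lemma \ref{tan}, $\|J_{\nu+1}^2\|\le C\delta_\nu\le\delta_{\nu+1}^{1/3}$.
\end{proof}

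\subsection{Green's function estimates}
The Newton scheme uses only the following consequence of the reduction.

\begin{prop}\label{green}
Let $\cN<\infty$, $y=(n,j)$ and $t=\jp y\le\cN^{1/3}$. Then there is $g_y\in\operatorname{Ran}P_{C_*t}$, with $C_*$ a constant, such that
$$\|g_y\|_0\le Ct^\tau,\qquad\|Lg_y-e^{in\cdot\varphi}e_j\|_0\le Ct^{-p}.$$
\end{prop}

\begin{proof}
Let $\nu$ be the last index with $N_\nu\le\cN$. Then $N_\nu>\cN^{2/3}$, so $N_\nu/t$ is large and $\delta_\nu\le t^{-8\tau}$.

Put $h=\fj(e^{in\cdot\varphi}e_j)$. By \eqref{loc}, $\Phi_\nu^{-1}h=h_1+O(t^{-3\tau})$, where $h_1$ has only components $(n',\alpha)\ne(0,0)$ with $|n'|,\jp\alpha\le Ct$. By Lemma \ref{div}, the vector $Z_1=\Phi_\nu K_{H_\nu}^{-1}h_1$ is well defined, and
$$\|Z_1\|\le Ct^\tau,\qquad\|KZ_1-h\|\le Ct^{-3\tau}.$$
By \eqref{loc}, $\|P^\perp_{C_*t/2}Z_1\|\le Ct^{-2\tau}$ for a large constant $C_*$.

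Let $P=P_{C_*t}$ and $Z=PZ_1$. Then
$$KZ-h=P(KZ_1-h)+[\sigma W,P]Z_1,\qquad\|[\sigma W,P]P_{C_*t/2}\|\le Ct^{-3\tau}.$$
So $\|KZ-h\|_0\le Ct^{-2\tau}$. Also $\|KZ-h\|_2\le Ct^{\tau+3}$. By interpolation, $\|KZ-h\|_1\le Ct^{(3-\tau)/2}\le Ct^{-p}$. Now take $g_y=\fp Z$ and use \eqref{LK}.
\end{proof}

\section{Construction of the solutions}\label{S5}
Let $\mathcal E$ be the space of real functions on $\T^b\times M$ that are even in $\varphi$. For $\mathbf u=(u,\zeta)\in\mathcal E\times\R^b$, put $\|\mathbf u\|_s=\|u\|_s+|\zeta|$ and
$$\cF(\mathbf u)=(\od)^2u+D_\omega^2u+\sum_l\zeta_l\Pi_lu+\varepsilon f(x,u)\in\mathcal E .$$
A zero of $\cF$ gives a solution of \eqref{nlw} with $\xi_l^2=\omega_l^2+\zeta_l$. The differential is
$$d\cF(w,\zeta')=Lw+\sum_l\zeta_l'\Pi_lu,\qquad\text{where}\quad\cV=\sum_l\zeta_l\Pi_l+\varepsilon\,\partial_uf(x,u).$$
Let $\mathbf u_0=(u_0,0)$. For functions of $\omega$, write $\|\cdot\|_{C^k}$ for the norm of $C^k(\Omega;\|\cdot\|_{\bar s})$. Sobolev indices in this section are integers. We use Moser's estimate $\|f(x,u)\|_s\le C_s(1+\|u\|_s)$ for bounded $u$, and the same estimate for $\partial_uf$.

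\subsection{A tame right inverse}
Put $a=3\tau$.

\begin{lem}\label{inv}
There is $\eta'>0$ with the following property. Let $\mathbf u(\omega)$ be smooth in all variables, and let $\|\mathbf u-\mathbf u_0\|_{C^2}$, $|\varepsilon|$ and $N^{-1}$ be at most $\eta'$. Suppose that at a point $\omega_0$, Condition \ref{cA} holds, Condition \ref{cB} holds up to scale $N^6$, and $\|\cF(\mathbf u)\|_1\le N^{-12\tau}$. Then for $|\omega-\omega_0|\le3N^{-a}$ there is a linear map $G(\omega):P_N\mathcal E\to P_{C_*N}\mathcal E\times\R^b$, smooth in $\omega$, such that $P_N\,d\cF\,G=1$ and
\begin{equation}\label{tame}
\|Gh\|_0\le N^a\|h\|_0,\qquad\|Gh\|_s\le C_sN^a\big(\|h\|_s+(1+\|u\|_s)\|h\|_0\big).
\end{equation}
In the $L^2$ operator norm, the $\omega$-derivatives of $G$ of order at most two are bounded by $N^{2a}$, and those of order three by $N^{2a}(1+\|\mathbf u\|_{C^3})$.
\end{lem}

\begin{proof}
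Fix an $\eta$ that is admissible in \S\S\ref{S3}--\ref{S4}. Since $L\partial_{\varphi_l}u=\partial_{\varphi_l}\cF(\mathbf u)$, assumptions \textbf{(S1)}--\textbf{(S3)} hold at $\omega_0$ with $\cN=N^3$.

Let $(\fb_y)$ be the orthonormal basis of $\mathcal E$ formed by the normalized products of $\cos n\cdot\varphi$ with the real basis on $M$. Each $\fb_y$ is a combination of at most four functions $e^{in\cdot\varphi}e_j$ of one weight $\jp y$. Let $N_*$ be a large constant. We define $G_0\fb_y$ for $\jp y\le N$, using the data at $\omega_0$.
\begin{itemize}
\item If $\jp y>N_*$, combine the functions given by Proposition \ref{green}, take the real part, and then the even part. Both operations commute with $L$. Call the result $w_y$, and put $G_0\fb_y=(w_y,0)$.
\item If $\fb_y=\sqrt2\cos\varphi_l\,\chi_l$, put $G_0\fb_y=(0,\zeta')$, where $\zeta'$ is $\sqrt2/a_l$ times the $l$-th unit vector.
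\item Every other $\fb_y$ with $\jp y\le N_*$ is an eigenfunction of $(\od)^2+D^2$. By Condition \ref{cA}, its eigenvalue $\Delta_y$ satisfies $|\Delta_y|\ge c(N_*)$. Put $G_0\fb_y=(\fb_y/\Delta_y,0)$.
\end{itemize}
Then $\|G_0h\|_s\le C_sN^{\tau+p}\|h\|_s$.

Write $P_N\,d\cF\,G_0=1+\mathsf E(\omega)$. At $\omega_0$ we have $\|\mathsf E\fb_y\|_0\le C\jp y^{-p}$ in the first case, and $\|\mathsf E\fb_y\|_0\le C(N_*)\eta'$ in the other two. Moving to $\omega$ changes $\mathsf E\fb_y$ by at most $CN^{\tau+2-a}\le N^{-2p}$. Choosing first $N_*$ and then $\eta'$, we obtain
$$\sum_y\|\mathsf E\fb_y\|_0\le\tfrac12,\qquad\|\mathsf E\fb_y\|_0\le C\jp y^{-p}.$$
So $\|(1+\mathsf E)^{-1}\|\le2$. Put $G=G_0(1+\mathsf E)^{-1}$. The derivatives of $\mathsf E$ of order at most two are $O(N^{\tau+p+2})$, and those of order three carry one extra factor $1+\|\mathbf u\|_{C^3}$. This gives all the $L^2$ bounds.

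For the higher norms, split $\mathsf E\fb_y$ at the weight $2C_*\jp y$. Only $\varepsilon\,\partial_uf(x,u)$ and $\zeta_l'\Pi_lu$ contribute above that weight. In the product term, the mode of $\partial_uf$ must have at least half the weight of the output. Hence
$$\|\mathsf E\fb_y\|_s\le C_s\jp y^{s-p}+C_s(1+\|u\|_s)N^{\tau+p}.$$
Summing over $y$ and interpolating, we get for $s\ge1$
\begin{align*}
\|\mathsf Eh\|_s&\le C_s\|h\|_{s-1}+C_s(1+\|u\|_s)N^{\tau+2p}\|h\|_0\\
&\le\tfrac12\|h\|_s+C_s'(1+\|u\|_s)N^{\tau+2p}\|h\|_0 .
\end{align*}
Apply this to $(1+\mathsf E)^{-1}h$. Since $2\tau+3p\le a$, the second bound in \eqref{tame} follows.
\end{proof}

\subsection{The Newton scheme}
\begin{proof}[Proof of Theorem \ref{main} \textbf{(1)}]
Put
$$a'=5a+\bar s+1,\qquad\beta=30a',\qquad\epsilon_i=|\varepsilon|^{\frac12(3/2)^i},\qquad M_i=\epsilon_i^{-1/\beta}\quad(i\ge0),$$
and $M_{-1}=0$. We construct trigonometric polynomials $\mathbf u_i(\omega)$, smooth on all of $\Omega$, with potentials $\cV_i$.

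Let $\cG_{-1}$ be the set where Condition \ref{cA} holds. Once $\mathbf u_i$ is known, let $\cG_i$ consist of those $\omega\in\cG_{i-1}$ for which $(\omega,\cV_i(\omega))$ is not $2\gamma N^{-\tau_1}$-doubly resonant at any integer scale $N\in(M_{i-1}^6,M_i^6]$. We shall arrange that
\begin{gather}
\|\cF(\mathbf u_i)\|_0\le\epsilon_i\quad\text{whenever }\operatorname{dist}(\omega,\cG_{i-1})\le3M_i^{-a},\label{n1}\\
1+\|\mathbf u_i\|_{C^3}\le M_i^{2a'},\qquad\|\mathbf u_{k+1}-\mathbf u_k\|_{C^2}\le\epsilon_k^{1/4}\quad(k<i).\label{n2}
\end{gather}
For small $\varepsilon$ these hold when $i=0$. Assume them for some $i$, and write $N=M_i$.

\underline{The correction.} For $k\le i$ we have $\|\cV_i-\cV_k\|_{\bar s}\le C\epsilon_k^{1/4}\ll\gamma M_k^{-6\tau_1}$. So on $\cG_i$, Condition \ref{cB} holds for $\cV_i$ up to scale $N^6$. By interpolation, $\|\cF(\mathbf u_i)\|_1\le C\epsilon_i^{1/2}\le N^{-12\tau}$ there. Thus Lemma \ref{inv} applies at every point of $\cG_i$.

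Choose a maximal $N^{-a}$-separated set $\{\omega_k\}\subset\cG_i$, and let $G_k$ be the corresponding right inverses. Take smooth functions $\varpi_k\ge0$, supported in $|\omega-\omega_k|<3N^{-a}$, with derivatives of order $q\le3$ bounded by $CN^{qa}$. We require that $\sum\varpi_k\le1$, with equality within distance $N^{-a}$ of $\cG_i$. The supports have bounded overlap. Put
$$\mathbf w_i=-\sum_k\varpi_kG_kP_N\cF(\mathbf u_i),\qquad\mathbf u_{i+1}=\mathbf u_i+\mathbf w_i .$$

\underline{Dependence on $\omega$.} By Lemma \ref{inv} and \eqref{n1},
$$\|\mathbf w_i\|_{C^0}\le N^{a'}\epsilon_i,\qquad\|\mathbf w_i\|_{C^3}\le CN^{5a+\bar s}(1+\|\mathbf u_i\|_{C^3})\le\tfrac12N^{3a'}.$$
Hence $\|\mathbf w_i\|_{C^2}\le C\|\mathbf w_i\|_{C^0}^{1/3}\|\mathbf w_i\|_{C^3}^{2/3}\le CN^{7a'/3}\epsilon_i^{1/3}\le\epsilon_i^{1/4}$. This proves \eqref{n2} for $i+1$.

\underline{Higher norms.} Put $B_i(s)=1+\sup_\omega\|\mathbf u_i\|_s$. For $s\ge2$, \eqref{tame} gives $\|\mathbf w_i\|_s\le C_sM_i^{a+2}B_i(s)$. Since $M_{i+1}=M_i^{3/2}$, iteration yields
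\begin{equation}\label{n3}
B_i(s)\le C_sM_i^{2a+6},\qquad\|\mathbf w_i\|_s\le C_sM_i^{3a+8},\end{equation}
with $C_s$ independent of $i$ and $\varepsilon$.

\underline{The new error.} Within distance $N^{-a}$ of $\cG_i$ we have $P_N\big(\cF(\mathbf u_i)+d\cF\,\mathbf w_i\big)=0$. By Taylor's formula and \eqref{n3} with $s=2\beta$,
\begin{align*}
\|\cF(\mathbf u_{i+1})\|_0&\le N^{2-2\beta}\|\cF(\mathbf u_i)+d\cF\,\mathbf w_i\|_{2\beta-2}+C\|\mathbf w_i\|_{\bar s}^2\\
&\le CN^{3a+10-2\beta}+CN^{2a'}\epsilon_i^2\le\epsilon_i^{3/2}.
\end{align*}
As $3M_{i+1}^{-a}\le N^{-a}$, this proves \eqref{n1} for $i+1$.

\underline{The limit.} By \eqref{n2}, $\mathbf u_i$ converges to some $\mathbf u=(u,\zeta)$ with
\begin{equation}\label{close}
\|\mathbf u-\mathbf u_0\|_{C^2}\le2|\varepsilon|^{1/8}.
\end{equation}
Interpolating between $\|\mathbf w_i\|_0\le\epsilon_i^{1/4}$ and \eqref{n3} gives convergence in every Sobolev norm, so $u(\omega)\in C^\infty$. On $\cG=\bigcap\cG_i$ we have $\cF(\mathbf u)=0$, and the limiting potential satisfies Condition \ref{cB} at all scales. Lemmas \ref{arith} and \ref{meas} give
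$$\Leb(\Omega\setminus\cG)\le C\sqrt\gamma+C\gamma\sum_NN^{-2},$$
with $C$ independent of $\gamma$. Fix $\gamma$ so that this is at most $\gamma_0/2$.

By \eqref{close}, the map $\omega\mapsto\xi=\big(\sqrt{\omega_l^2+\zeta_l(\omega)}\,\big)_l$ is $O(|\varepsilon|^{1/8})$-close to the identity in $C^1(\Omega)$. It is therefore injective, with Jacobian close to $1$. For small $\varepsilon$, the set $\Xi=\xi(\cG)\cap\Omega$ has the required properties.
\end{proof}

\section{Linear stability}\label{S6}
\begin{proof}[Proof of Theorem \ref{main} \textbf{(2)} and \textbf{(3)}]
Let $\omega\in\cG$, and let $\cV$ be the limiting potential. Then $D_\omega^2+\cV=D_\xi^2+\varepsilon\,\partial_uf(x,u)$ and $L\partial_{\varphi_l}u=0$. So \textbf{(S1)}--\textbf{(S3)} hold with $\cN=\infty$ and $\eta=C|\varepsilon|^{1/8}$, and Theorem \ref{step} applies at every step.

By \eqref{high}, $|R_\nu|_s\le(|R_\nu|_0|R_\nu|_{2s})^{1/2}=O(\delta_\nu^{1/2})$ for each $s$. By \eqref{Xnu}, $|X_\nu|_s=O(\delta_\nu^{1/4})$. Hence $S_\nu$ and $H_\nu-H_0$ converge in every norm $|\cdot|_s$. The limit $\Phi_\infty=e^{iX}U^\sharp(1+S_\infty)$ is symplectic and conjugates $\sigma(D+W)$ to a normal form $H_\infty$. Letting $\nu\to\infty$ in Lemma \ref{tan}, we find $\mathsf y_l\in\E_0$ with
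\begin{equation}\label{ker}
Z_l=\Phi_\infty\mathsf y_l,\qquad\operatorname{Ran}J_\infty\subset\operatorname{span}\{\mathsf y_l\}\subset\ker J_\infty .
\end{equation}

On a block $\alpha=(\mathcal C,+)$, the matrix $H_\infty$ is self-adjoint and within $C\eta\jp\alpha^{-3\tau}$ of $\diag(\tilde\mu_j)$. Diagonalize it by a constant unitary matrix, and then apply the gauge $e_j\mapsto e^{-i\tilde\bn(j)\cdot\varphi}e_j$, $j\in\Gamma_\perp$. Let $U_3$ be the resulting gauge, which fixes each $\chi_l$, and put $\Phi=\Phi_\infty U_3^\sharp$. Then $\Phi$ conjugates $\sigma(D+W)$ to the operator $H$ that equals $J_\infty$ on $\E_0$ and $H(\mu^\infty)$ on the normal blocks. By Weyl's inequality and Proposition \ref{classes} \textbf{(2)}, $|\mu_j^\infty-\lambda_j|\le C\eta/\jp j$.

Each factor of $\Phi$ is uniformly bounded and strongly continuous on every $H^s(M)^2$, and so is its inverse. For finitely supported $v$, the function $Z(t)=\Phi(\varphi+\omega t)e^{-itH}v$ is a smooth solution of $i\dot Z=\sigma(D+W(\varphi+\omega t))Z$. By density and uniqueness, this formula describes all solutions in $H^s(M)^2$.

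The map $(\fp,\fq)$ identifies the $\iota$-invariant elements of $H^s(M)^2$ with $\mathcal H^s$. It carries $-i\jp{\sigma\,\cdot,\cdot}$ to the standard symplectic form, and the equation for $Z$ to \eqref{var}. Take $\Psi=(\fp,\fq)\Phi$, and let $\mathsf J$ be the restriction of $-iJ_\infty$ to the $\iota$-invariant part of $\E_0$. This proves \textbf{(2)}, and \textbf{(3)} is \eqref{ker}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We have $e^{t\mathsf J}\mathsf y=\mathsf y+t\sum c_l\mathsf y_l$, where $\mathsf J\mathsf y=\sum c_l\mathsf y_l$. So the function in the corollary equals $\Psi(\varphi+\omega t)\big(\mathsf y,(e^{-it\mu_j^\infty}z_j)_j\big)$, which obeys the stated bound. It is a uniform limit of the quasiperiodic functions obtained by truncating $z$, and is therefore almost periodic. The norm of a nonzero solution is bounded away from zero and grows at most linearly, so the Lyapunov exponents vanish.
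\end{proof}

\appendix
\section{Proof that Condition \ref{cA} is typical}
\begin{lem}\label{arith}
For small $\gamma$, Condition \ref{cA} fails on a set of measure at most $C\sqrt\gamma$, with $C$ independent of $\gamma$. The determinant in part \textbf{(1)} does not vanish identically if the $v_i$ are linearly independent for some $\omega$.
\end{lem}

\begin{proof}
Let $\mathbf e$ be the first unit vector of $\R^{1+d}$. Then
$$v_1\wedge\dots\wedge v_q=\mathbf k+\mathbf e\wedge\sum_l\omega_l\mathbf k_l,\qquad\mathbf k=k_1\wedge\dots\wedge k_q,$$
where the $\mathbf k_l$ lie in the lattice $\bigwedge^{q-1}\Gamma$ and do not depend on $\omega$. By the Cauchy--Binet formula, the determinant equals $|\mathbf k|^2-|\sum_l\omega_l\mathbf k_l|^2$. It vanishes identically only if $\mathbf k$ and all $\mathbf k_l$ vanish. This proves the second assertion.

If all $\mathbf k_l=0$ and $\mathbf k\ne0$, the determinant is at least a positive constant $c_\Gamma$. If some $\mathbf k_l\ne0$, it is quadratic in $\omega_l$, with leading coefficient of modulus at least $c_\Gamma$. So each tuple excludes measure at most $C\sqrt\gamma N^{-\tau_0/2}$. There are at most $CN^{\tau_0/2-2}$ tuples for each $N$, and we sum over $N$.

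In part \textbf{(2)}, the case $n=0$ holds for $\gamma<2\sqrt m$. Each triple with $n\ne0$ excludes measure at most $C\gamma(\jp n\jp j\jp k)^{-p}$, and these bounds are summable.
\end{proof}

\section{Chains near the light cone}
The following lemma is a variant of the separation lemmas in \cite{Bou05,BB12,BM19}, and the proof is theirs. It restricts only the increments of $Q$.

\begin{lem}\label{chain}
There is $C_0=C_0(b,d)$ such that the following holds for all large $B$ and all $\omega$ satisfying Condition \ref{cA}. Let $x_0,\dots,x_\ell\in\R\times\Gamma$ have distinct components in $\Gamma$. Suppose that each step has the form $x_i-x_{i-1}=(\omega\cdot n_i,k_i)$ with
$$|n_i|+|k_i|\le B,\qquad|Q(x_i)-Q(x_{i-1})|\le B^2 .$$
Then $\ell<B^{C_0}$.
\end{lem}

\begin{proof}
Put $\ell_0=1$ and $\ell_{q+1}=\lceil(B\ell_q)^{d(\tau_0+2d+5)}\rceil$. We show by induction on $q\le d+1$ that any $\ell_q$ consecutive steps span a space of dimension at least $q+1$. For $q=d+1$ this means that $\ell<\ell_{d+1}$, which proves the lemma. The case $q=0$ is clear.

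Assume the claim for some $q\le d$, and suppose that $\ell_{q+1}$ consecutive steps span a space $F$ of dimension $q+1$. Then any $\ell_q$ consecutive steps among them already span $F$. So for each point $x_i$ of this stretch, $F$ has a basis of steps $v=x_l-x_{l-1}$ with $|l-i|\le\ell_q$. For such a step,
$$2Q(x_{l-1},v)=Q(x_l)-Q(x_{l-1})-Q(v)=O(B^2),$$
and hence $|Q(x_i,v)|\le C\ell_qB^2$.

By Condition \ref{cA} and Lemma \ref{arith}, the Gram determinant of this basis has modulus at least $cB^{-\tau_0}$. So $Q$ is nondegenerate on $F$. By Cramer's rule, the $Q$-orthogonal projection of $x_i$ onto $F$ has Euclidean norm at most $C\ell_qB^{\tau_0+2d+3}$. The differences $x_i-x_{i'}$ lie in $F$, so they are differences of these projections. Thus more than $\ell_{q+1}$ distinct points of $\Gamma$ lie in a ball of radius $\ell_qB^{\tau_0+2d+4}$. This is impossible for large $B$.
\end{proof}

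\end{document}
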